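# On the support of solutions to stochastic heat equations with stable noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $\partial_tu=\frac12\Delta u+\sigma(u)\dot L$ on $\mathbb R^d$, where $\dot L$ is a spectrally positive $\beta$-stable white noise, $\beta\in(1,2]$ and $d<2/(\beta-1)$. For a class of coefficients containing all increasing concave functions that vanish at $0$, we prove two sharp integral tests. The first decides between compact support and strict positivity, and the second between extinction and survival. In particular, the support is compact for $\sigma(v)=v^\gamma$ and every $\gamma\in(0,1)$, which settles the cases left open by Hughes. For Gaussian noise, the support is compact if and only if $\int_0^1v\,\sigma(v)^{-2}dv<\infty$, and the solution dies out if and only if $\int_0^1v^3\sigma(v)^{-4}dv<\infty$. The proofs treat the solution as an ambit field with an arbitrary predictable volatility.

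## 1 Introduction and main results

The heat equation spreads mass over the whole space instantly. Since the late 1980s it has been known that a multiplicative noise can prevent this, provided that it acts strongly enough on small values of the solution. In this paper we determine how strong it has to be for the equation

$$\partial_tu=\tfrac12\Delta u+\sigma(u)\dot L,\qquad t>0,\ x\in\mathbb R^d.\tag{1.1}$$

We fix $\beta\in(1,2]$ and $d\in\mathbb N$ such that

$$\mu:=1-d(\beta-1)/2>0 .$$

The noise is a white noise relative to a filtration $(\mathcal F_t)$ satisfying the usual conditions. For $\beta<2$ we have $L(dr,dy)=\int_0^\infty z\,\widetilde\Pi(dr,dy,dz)$, where $\widetilde\Pi$ is the compensated version of a Poisson measure $\Pi$ with intensity $dr\,dy\,\nu(dz)$. Here $\nu(dz)=c_\beta z^{-1-\beta}dz$ is normalised by $\int(e^{-az}-1+az)\,\nu(dz)=a^\beta$ for $a\geq0$. For $\beta=2$, which forces $d=1$, $L$ is a Gaussian white noise with variance $2\,dr\,dy$.

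It is convenient to replace $\sigma(u)$ by a general predictable field $H\ge0$, called the volatility. A *solution* is an adapted càdlàg process $X$, with values in the finite measures on $\mathbb R^d$ under the weak topology, that has three properties:

- $X_0$ is deterministic, nonzero and compactly supported.
- $X_t(dx)=u_t(x)\,dx$ for almost every $(\omega,t)$.
- For all $\varphi\in C_c^\infty(\mathbb R^d)$ and $t\geq0$, almost surely $\int_0^t\!\int|\varphi H|^\beta\,dy\,dr<\infty$ and

$$\langle X_t,\varphi\rangle=\langle X_0,\varphi\rangle+\int_0^t\langle X_r,\tfrac12\Delta\varphi\rangle\,dr+\int_0^t\!\!\int\varphi(y)H_r(y)\,L(dr,dy).\tag{1.2}$$

Equation (1.1) is the case $H=\sigma(u)$. We write $|X_t|$ for the total mass, $\zeta=\inf\{t:|X_t|=0\}$ for the extinction time, and $B_R$ for the closed centred ball of radius $R$. We say that $X$ has the *compact support property* if, almost surely, $\bigcup_{r\le t}\operatorname{supp}X_r$ is bounded for every $t$.

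Solutions of (1.1) were constructed by Shiga [14] for $\beta=2$ and continuous $\sigma$ of linear growth with $\sigma(0)=0$. Mytnik [13] constructed them for $\beta<2$ and $\sigma(v)=v^\gamma$ with $0<\gamma\beta<1+2/d$. The study of their support began with Iscoe's work [6] on super-Brownian motion. The following theorem collects the closest earlier results. We do not use them in the proofs.

**Theorem 1.1 (Earlier results).** *Consider (1.1), with a continuous initial density when $\beta=2$.*

*(i) Let $\beta=2$ and $\sigma(v)=v^\gamma$. The compact support property holds for $0<\gamma<1$ (Shiga [14], Mueller and Perkins [12], Krylov [8]). For $\gamma=1$ the solution is strictly positive (Mueller [11]).*

*(ii) Let $\beta=2$ and $\sigma(v)=v\log^\alpha(1/v)$ near $0$. The solution is strictly positive for $\alpha<1/4$, and the compact support property holds for $\alpha>5/2$ (Han, Kim and Yi [4]).*

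*(iii) Let $\beta<2$ and $\sigma(v)=v^\gamma$. The compact support property holds if $d=1$ and $2-\beta<\gamma<1$, and also if $d\ge2$ and $1/\beta\le\gamma<1$ (Hughes [5]).*

Two problems remain. One is the compact support property for the missing exponents in (iii). The other is the exact boundary between compact support and positivity, which to our knowledge has been open even for Gaussian noise. We solve both under the following assumptions.

**Assumption (A):** The function $\sigma:[0,\infty)\to[0,\infty)$ is nondecreasing and vanishes exactly at $0$, and $\sigma(v)/v$ is nonincreasing.

**Assumption (B1):** $H\ge\sigma(u)$ almost everywhere.

**Assumption (B2):** $H\le\sigma(u)$ almost everywhere.

Assumption (A) is in force throughout, and solutions of (1.1) satisfy both (B1) and (B2). Define

$$\kappa(v)=\Big(\frac{\sigma(v)}v\Big)^{\beta/\mu},\qquad I_1=\int_0^1\frac{dv}{v\sqrt{\kappa(v)}},\qquad I_2=\int_0^1\frac{dv}{v\,\kappa(v)} .$$

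Since $\kappa$ is nonincreasing, $I_1<\infty$ implies $I_2<\infty$. Our main result is the following.

**Theorem 1.2.** *Let $X$ be any solution.*

*(i) If (B1) holds and $I_1<\infty$, then $X$ has the compact support property.*

*(ii) If (B2) holds and $I_1=\infty$, then $X$ is strictly positive up to extinction. More precisely, almost surely, for all $0<a<b<\zeta$ and $R>0$ there is a random $\varepsilon>0$ such that*

$$X_t(dx)\ge\varepsilon\,dx\quad\text{on }B_R,\qquad\text{for all }t\in[a,b].$$

*(iii) If (B1) holds and $I_2<\infty$, then $\zeta<\infty$ almost surely. If (B2) holds and $I_2=\infty$, then $\zeta=\infty$ almost surely.*

The main obstacle is that each jump of the noise creates a point mass. The solution therefore has high peaks, on which a sublinear coefficient has little relative effect.

To control these peaks we adapt the method of Basse-O'Connor, Heinrich and Podolskij [1] for Lévy semi-stationary processes. They handle moving averages with random volatility by separating the large jumps, estimating the rest in $L^p$ with $p>\beta$, and using the weak $L^\beta$ inequality of Kwapień and Woyczyński [9]. Their estimates need no independence between volatility and noise. Our solution is a space-time moving average of this kind, that is, an ambit field. Combined with nonnegativity, their method gives a reverse Hölder inequality whose constant does not depend on the volatility (Proposition 3.2). All parts of Theorem 1.2 rest on it.

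**Remark 1.3.** The theorem applies to every weak solution, and we use neither uniqueness nor a comparison principle. We make no new existence claim. Multiplying $\sigma$ by a constant does not change the tests. The proof of (i) uses (B1) only on $\{u\le v_0\}$, with $v_0>0$ arbitrarily small.

**Remark 1.4.** One may think of $\kappa(v)$ as the rate at which the noise destroys a density of height $v$. The two tests then resemble those for the absorption equation $\partial_tw=\frac12\Delta w-\kappa(w)w$; see Kalashnikov [7].

Section 2 applies the theorem to concrete coefficients. Section 3 contains the estimates on Lévy integrals, and Section 4 the proof of Theorem 1.2.

## 2 Some applications

We first complete Theorem 1.1(iii). Strict positivity is always meant in the sense of Theorem 1.2(ii).

**Corollary 2.1.** *Let $H=u^\gamma$. If $0<\gamma<1$, then almost surely $\zeta<\infty$ and $\bigcup_{t\ge0}\operatorname{supp}X_t$ is bounded. If $\gamma=1$, then almost surely $\zeta=\infty$ and $X$ is strictly positive.*

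*Proof.* Here $\kappa(v)=v^{-(1-\gamma)\beta/\mu}$. Both integrals converge for $\gamma<1$ and diverge for $\gamma=1$. Moreover, $X_t=0$ for $t\geq\zeta$; see Section 3. ∎

For the linear equation with Lévy noise, almost sure positivity at a fixed space-time point is due to Berger and Lacoin [3]. The lower bound above is locally uniform in time and space.

Logarithmic corrections reveal a third regime, in which the solution fills the whole space immediately and later vanishes everywhere at once.

**Corollary 2.2.** *Let $H=u\log^\alpha(e+1/u)$ with $\alpha>0$, and $H=0$ where $u=0$. Almost surely the following holds.*

| Range of $\alpha$ | For $\beta=2$ | Spatial behaviour | Lifetime |
|---|---|---|---|
| $\alpha\le\mu/\beta$ | $\alpha\le1/4$ | strictly positive | $\zeta=\infty$ |
| $\mu/\beta<\alpha\le2\mu/\beta$ | $1/4<\alpha\le1/2$ | strictly positive before $\zeta$ | $\zeta<\infty$ |
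| $\alpha>2\mu/\beta$ | $\alpha>1/2$ | compact support | $\zeta<\infty$ |

*Proof.* The function $\sigma(v)=v\log^\alpha(e^\alpha+1/v)$ satisfies (A), and $H$ lies between two positive multiples of $\sigma(u)$. Since $\kappa(e^{-h})\sim h^{\alpha\beta/\mu}$ as $h\to\infty$, we have $I_j<\infty$ exactly when $j\alpha\beta>2\mu$. ∎

**Corollary 2.3.** *Let $\beta=2$ and let $u$ be a continuous solution of (1.1). The compact support property holds if and only if $\int_0^1v\,\sigma(v)^{-2}dv<\infty$. Otherwise, almost surely, $u_t(x)>0$ for all $0<t<\zeta$ and $x\in\mathbb R$. Extinction has probability one if $\int_0^1v^3\sigma(v)^{-4}dv<\infty$, and probability zero otherwise.*

*Proof.* We have $\kappa(v)=(\sigma(v)/v)^4$, and $\zeta>0$ by right-continuity. ∎

## 3 Preliminaries: Estimates on Lévy integrals

In this section $C$ depends only on $d$ and $\beta$. We write $\mathbb P_S$ and $\mathbb E_S$ for conditioning on $\mathcal F_S$.

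Part (i) of the next lemma is a one-sided form of the weak $L^\beta$ inequality in [9, Theorem 9.5.3] and [1, Lemma 3.2]. Part (ii) is a converse. The use of such converses for support problems goes back to Krylov [8]; see also [5].

**Lemma 3.1.** *Let $F\ge0$ be predictable with $A_t=\int_0^t\!\int F^\beta\,dy\,dr<\infty$, and put $M_t=\int_0^t\!\int F\,dL$. Let $S\le\tau$ be bounded stopping times and let $\lambda>0$ be $\mathcal F_S$-measurable.*

*(i) We have $\mathbb P_S(M_t-M_S\le-\lambda\text{ for some }t\in[S,\tau])\le4\lambda^{-\beta}\,\mathbb E_S[A_\tau-A_S]$.*

*(ii) If $|M_t-M_S|\le\lambda$ for $S\le t<\tau$, then $\mathbb E_S[A_\tau-A_S]\le e^2\lambda^\beta$.*

*Proof.* Put $Z_t=(M_{t\wedge\tau}-M_{t\wedge S})/\lambda$ and $A'_t=(A_{t\wedge\tau}-A_{t\wedge S})/\lambda^\beta$. The local martingale $Z$ has no negative jumps. By Itô's formula and the normalisation of $L$, the process $e^{-Z_t}-\int_0^te^{-Z_{r-}}dA'_r$ is a local martingale.

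For (i), stop $Z$ when it reaches $-1$. The nonnegative process $e^{-Z}-1+Z$ then has a compensator bounded by $eA'$, and it equals $e-2$ if the level is reached. Localisation and Fatou's lemma give the claim, since $e/(e-2)<4$.

In (ii) we have $e^{-Z_t}\le e$ for all $t$, including $t=\tau$, and $e^{-Z_{r-}}\ge e^{-1}$ for $r\le\tau$. Localisation gives $e^{-1}\mathbb E_S[A'_\tau]\le e$. ∎

We next enlarge the class of test functions. Take $\varphi_n\in C_c^\infty$ with $0\le\varphi_n\uparrow1$ and $|\Delta\varphi_n|\le1$, and let $K>|X_0|$. Before time $t\wedge\inf\{r:|X_r|>K\}$, the stochastic integrals in (1.2) are bounded by $K(1+t)$. Lemma 3.1(ii) and monotone convergence therefore show that $\int_0^t\!\int H^\beta<\infty$ almost surely. By dominated convergence, (1.2) extends to smooth functions with bounded derivatives of order at most two. The usual Riemann sum argument extends it to such functions depending smoothly on time.

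Let $\rho_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$, and write $P_tX_r(x)=\int\rho_t(x-y)X_r(dy)$. Given $T>0$ and $x\in\mathbb R^d$, put $\phi_t(y)=\rho_{T-t}(x-y)$. Testing against $\phi_t$ gives

$$N_t=N_t^{T,x}:=P_{T-t}X_t(x)=P_TX_0(x)+\int_0^t\!\!\int\phi_r(y)H_r(y)\,L(dr,dy),\qquad t<T.\tag{3.1}$$

Thus $N$ is a nonnegative local martingale without negative jumps. Testing against $1$ shows the same for $|X_t|$. Both are supermartingales, so $\mathbb E[P_sX_t(x)]\le P_{t+s}X_0(x)$.

Every nonnegative càdlàg supermartingale $Z$ satisfies

$$\mathbb P_S\Big(\sup_{t\ge S}Z_t\ge\lambda\Big)\le1\wedge(Z_S/\lambda),\tag{3.2}$$

and it is absorbed at zero as soon as it or its left limit vanishes. Hence, almost surely, $X_t=0$ for $t\ge\zeta$ and $\inf_{t\le b}|X_t|>0$ for every $b<\zeta$.

Note that $N_t=\int\phi_tu_t\,dy$ for almost every $t$. Our key estimate turns a bound on this $L^1$ norm into a bound on an $L^\beta$ norm. It requires neither (B1) nor (B2).

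**Proposition 3.2.** *Let $s>0$, let $S\le\tau\le(S+s)\wedge T$ be stopping times, and let $\lambda>0$ be $\mathcal F_S$-measurable. Suppose that $N_t\le\lambda$ for $S\le t<\tau$. Then*

$$\mathbb E_S\int_S^\tau\!\!\int(\phi_tH_t)^\beta\,dy\,dt\le C\lambda^\beta,\qquad\mathbb E_S\int_S^\tau\!\!\int(\phi_tu_t)^\beta\,dy\,dt\le C\lambda^\beta s^\mu.\tag{3.3}$$

*Proof.* By monotone convergence we may assume that $\tau\le T'$ for a constant $T'<T$. The first inequality is Lemma 3.1(ii), because $0\le N\le\lambda$ on $[S,\tau)$.

If $\beta<2$, fix $p\in(\beta,2]$ with $\mu_p:=1-d(p-1)/2>0$. If $\beta=2$, put $p=2$ and $\mu_p=\mu$. For $r<t<T$ we have

$$\phi_t(y')\,\rho_{t-r}(y'-y)=\phi_r(y)\,q_{r,t}(y,y'),$$

where $q_{r,t}(y,\cdot)$ is the Gaussian transition density of a Brownian bridge. Its variance in each coordinate is $(t-r)(T-t)/(T-r)$, which is at least $\frac12\min(t-r,T-t)$. Hence

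$$\int_r^{(r+2s)\wedge T}\!\!\int q_{r,t}(y,y')^p\,dy'\,dt\le Cs^{\mu_p}.\tag{3.4}$$

Let $0<\varepsilon<s\wedge(T-T')$ and $F=\phi H1_{(S,\tau]}$. Fix $t\le T'$ and $y'$, and apply (3.1) to $N^{t+\varepsilon,y'}$. Almost surely on $\{S\le t<\tau\}$,

$$\phi_{t+\varepsilon}(y')P_\varepsilon X_t(y')=U(t,y')+\int_{(t-s)_+}^t\!\int q_{r,t+\varepsilon}(y,y')F_r(y)\,L(dr,dy),\tag{3.5}$$

where $U(t,y')=\int q_{S,t+\varepsilon}(y,y')\phi_S(y)X_S(dy)$. On $\{S<\tau\}$ the measure $\phi_SX_S$ has mass at most $\lambda$. Jensen's inequality and (3.4) give

$$\int_S^\tau\!\!\int U^p\,dy'\,dt\le C\lambda^ps^{\mu_p}.$$

Suppose that $\beta<2$, and split the stochastic integral in (3.5) according to whether $zF\le\lambda$ or $zF>\lambda$. An atom $(r,y,z)$ of $\Pi$ with $r\in(S,\tau)$ produces a jump of $N$ of size $zF_r(y)$, and no such jump exceeds $\lambda$. On $\{t<\tau\}$ the large jump part is therefore minus its compensator, so it is nonpositive. Thus the integral in (3.5) is at most

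$$V(t,y')=\int_{(t-s)_+}^t\!\int\!\!\int q_{r,t+\varepsilon}(y,y')\,zF_r(y)1_{\{zF_r(y)\le\lambda\}}\,\widetilde\Pi(dr,dy,dz).$$

We have $\int(zF)^p1_{\{zF\le\lambda\}}\nu(dz)=C\lambda^{p-\beta}F^\beta$. Since $p\le2$, the Burkholder–Davis–Gundy inequality yields

$$\mathbb E_S|V(t,y')|^p\le C\lambda^{p-\beta}\,\mathbb E_S\int_{(t-s)_+}^t\!\int q_{r,t+\varepsilon}(y,y')^pF_r(y)^\beta\,dy\,dr .$$

For $\beta=2$, let $V$ be the whole integral in (3.5). The same bound then follows from Itô's isometry.

Integrate over $(t,y')$, using (3.4) and the first inequality in (3.3). As the left side of (3.5) is nonnegative, we obtain

$$\mathbb E_S\int_S^\tau\!\!\int(\phi_{t+\varepsilon}P_\varepsilon X_t)^p\,dy\,dt\le C\lambda^ps^{\mu_p}.$$

Letting $\varepsilon\downarrow0$, Fatou's lemma gives the same bound for $g=\phi_tu_t$. Finally, $\int_S^\tau\!\int g\le\lambda s$, and $g^\beta\le\ell^{\beta-1}g+\ell^{\beta-p}g^p$ for every $\ell>0$. The choice $\ell=\lambda s^{-d/2}$ proves the second inequality in (3.3). ∎

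## 4 Proofs

Proposition 3.2 is used in two directions. Under (B1), it shows that a density below $\eta$ decays over times much longer than $1/\kappa(\eta)$. We iterate this by fractional moments and coarse graining, a technique from the theory of directed polymers [2, 10]. Under (B2), it shows that a density above $\eta$ is unlikely to decay over much shorter times. We iterate this through successive levels, in the spirit of Mueller [11].

Let $X_0$ be supported in $B_{R_0}$. Put $h_k=4^k$ and $\kappa_k=\kappa(e^{-h_k})$. By (A), the sequence $\kappa_k$ is nondecreasing and $\kappa_k\le Ce^{\beta h_k/\mu}$. The substitution $v=e^{-h}$ and Cauchy condensation give

$$I_j<\infty\iff\sum_kh_k\kappa_k^{-j/2}<\infty,\qquad j=1,2.\tag{4.1}$$

For $0<s<s'$ we have $|y-x'|^2/s'\le|y-x|^2/s+|x-x'|^2/(s'-s)$. This gives the classical Harnack inequality

$$P_{s'}X_t(x')\ge(s/s')^{d/2}\exp\Big(-\frac{|x-x'|^2}{2(s'-s)}\Big)P_sX_t(x).\tag{4.2}$$

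In Lemmas 4.1 and 4.2, constants depend only on $d$ and $\beta$. Elsewhere they may also depend on $\sigma$, $X_0$ and fixed localisation parameters, but never on $k$.

### 4.1 Proof of Theorem 1.2 (i)

**Lemma 4.1.** *Assume (B1). There exist $\Lambda\ge1$ and weights $w_z>0$, $z\in\mathbb Z^d$, with $\sum_zw_ze^{|z|}\le e^{-1}$ and the following property. Let $\eta>0$ and $s\ge\Lambda/\kappa(\eta)$, and put $Y_t(x)=(P_sX_t(x))^{1/2}$. Then, for all $t$ and $x$,*

$$(P_{4s}X_t(x))^{1/2}\le C\sum_zw_zY_t(x+\sqrt s\,z),\tag{4.3}$$

$$\mathbb E_t[Y_{t+s}(x)]\le\sum_zw_zY_t(x+\sqrt s\,z)\qquad\text{on }\{P_{4s}X_t(x)\le\eta/\Lambda\}.\tag{4.4}$$

*Proof.* By considering the lattice point nearest to $y/\sqrt s$, we see that $\rho_{4s}(y)\le C\sum_ze^{-|z|^2/16}\rho_s(y-\sqrt s\,z)$. Subadditivity of the square root gives (4.3), with $w_z$ a sufficiently small multiple of $e^{-|z|^2/32}$.

Let $N=N^{t+4s,x}$, with kernel $\phi$, and let $\widetilde N=N^{t+2s,x}$. Then $Y_{t+s}(x)=\widetilde N_{t+s}^{1/2}$ and $\widetilde N_t\le CN_t$. By (4.3), it suffices to show that for each $\varepsilon>0$ we can choose $\Lambda$ such that

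$$\mathbb E_t[\widetilde N_{t+s}^{1/2}]\le\varepsilon N_t^{1/2}\qquad\text{on }\{N_t\le\eta/\Lambda\}.\tag{4.5}$$

This is trivial where $N_t=0$. Otherwise take $K>1$, and put $\lambda=KN_t$ and $\tau=\inf\{r\ge t:N_r>\lambda\}\wedge(t+s)$.

For $r\in[t,t+s]$, the function $\chi_r=s^{d/2}\phi_r$ satisfies

$$\chi_r\le1,\qquad\int\chi_r\,dy=s^{d/2},\qquad\rho_{t+2s-r}(x-\cdot)\le C\chi_r\phi_r .$$

Where $u\le\eta$, assumptions (A) and (B1) give $u\le\kappa(\eta)^{-\mu/\beta}H$. Where $u>\eta$, we use $u\le\eta^{1-\beta}u^\beta$ and $\chi_r\le\chi_r^{\beta-1}$. Thus, for almost every $r$,

$$\widetilde N_r\le C\kappa(\eta)^{-\mu/\beta}\int\chi_r\phi_rH_r\,dy+Cs^{1-\mu}\eta^{1-\beta}\int(\phi_ru_r)^\beta\,dy .$$

Integrate over $r\in[t,\tau]$, and apply Hölder's inequality to the first term, noting that $\int_t^{t+s}\!\int\chi^{\beta/(\beta-1)}\le s^{1+d/2}$. Proposition 3.2 then gives

$$\frac1s\,\mathbb E_t\int_t^\tau\widetilde N_r\,dr\le C\lambda(s\kappa(\eta))^{-\mu/\beta}+C\lambda^\beta\eta^{1-\beta}\le CN_t\big(K\Lambda^{-\mu/\beta}+K^\beta\Lambda^{1-\beta}\big).$$

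The process $\widetilde N^{1/2}$ is a supermartingale, and $\mathbb P_t(\tau<t+s)\le1/K$ by (3.2). The Cauchy–Schwarz inequality therefore yields

$$\mathbb E_t[\widetilde N_{t+s}^{1/2}]\le\frac1s\int_t^{t+s}\mathbb E_t[\widetilde N_r^{1/2}]\,dr\le\Big(\frac1s\,\mathbb E_t\int_t^\tau\widetilde N_r\,dr\Big)^{1/2}+\Big(\frac{CN_t}K\Big)^{1/2}.$$

Choosing first $K$ and then $\Lambda$ large proves (4.5). ∎

Now assume $I_1<\infty$ and set

$$s_k=\max\{\Lambda/\kappa_{k-1},\,h_k^{-4}\}.\tag{4.6}$$

By (4.1), $\sum_kh_k\sqrt{s_k}<\infty$. Fix $t_\infty,M>0$ and define

$$\Omega_M=\Big\{\sup_t|X_t|\le M\Big\},\qquad E(R,h)=\Big\{\sup_{t\le t_\infty}X_t(B_R^c)\le e^{-h}\Big\}.$$

We claim that for all large $k$, uniformly in $R\in[R_0,2h_k]$,

$$\mathbb P\Big(\big(\Omega_M\cap E(R,h_k)\big)\setminus E(R+6h_k\sqrt{s_k},\,h_{k+1})\Big)\le e^{-h_k}.\tag{4.7}$$

Write $h=h_k$, $s=s_k\le1$ and $R'=R+6h\sqrt s$. We use Lemma 4.1 with $\eta=e^{-h/4}$.

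*Step 1: grid times.* Let $\Gamma_i$ be the event that $|X_{js}|\le M$ and $X_{js}(B_R^c)\le e^{-h}$ for all $0\le j<i$. Then $\Gamma_{i+1}\in\mathcal F_{is}$. On $\Gamma_{i+1}$, for $|x|>R+h\sqrt s$ and large $k$,

$$P_{4s}X_{is}(x)\le h^{2d}\big(e^{-h}+Me^{-h^2/8}\big)\le\eta/\Lambda .$$

So (4.4) shows that $f_i(x)=\mathbb E[Y_{is}(x)1_{\Gamma_i}]$ satisfies

$$f_{i+1}(x)\le\sum_zw_zf_i(x+\sqrt s\,z),\qquad|x|>R+h\sqrt s .$$

We deduce that, for all $i$ and $x$,

$$f_i(x)\le\bar f(x):=\exp\big(2h-(|x|-R)/\sqrt s\big).\tag{4.8}$$

Indeed, $f_i\le(s^{-d/2}|X_0|)^{1/2}\le e^h$, which proves (4.8) when $|x|\le R+h\sqrt s$. For the other $x$, the case $i=0$ follows from $f_0(x)\le\exp(h-(|x|-R)^2/(4s))$. The induction step follows from $\sum_zw_ze^{|z|}\le1$.

*Step 2: intermediate times.* Let $\mathcal X=\{x\in\sqrt s\,\mathbb Z^d:|x|\ge R'-\sqrt{ds}\}$. On $[is,(i+1)s]$, the process $Z_t=\sum_{x\in\mathcal X}N_t^{(i+4)s,x}$ is a nonnegative càdlàg supermartingale, and $X_t(B_{R'}^c)\le CZ_t$. We use (3.2), the bound $1\wedge v\le\sqrt v$, (4.3) and (4.8) to obtain

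$$\mathbb P\Big(\Gamma_i,\ \sup_{is\le t\le(i+1)s}X_t(B_{R'}^c)>e^{-4h}\Big)\le Ce^{2h}\sum_{x\in\mathcal X}\bar f(x)\le C\Big(1+\frac{R'}{\sqrt s}\Big)^{d-1}e^{-2h}.$$

Here $R'/\sqrt s\le Ch^3$, and at most $Ch^4$ indices satisfy $is\le t_\infty$. For each of them, $\Omega_M\cap E(R,h)\subset\Gamma_i$. Summing over $i$ proves (4.7).

*Step 3: iteration.* For $t\le t_\infty$, the supermartingale $\int_{|x|>h-1}N_t^{t_\infty+1,x}dx$ dominates $X_t(B_h^c)/C$. Its initial value is at most $Ce^{-h^2/C}$. By (3.2), $\mathbb P(E(h,h))\to1$ as $h\to\infty$.

For large $k_0$, put $R_{k_0}=h_{k_0}$ and $R_{k+1}=R_k+6h_k\sqrt{s_k}$. Then $R_k\le2h_k$, and $R_k$ increases to a finite limit $R_\infty$. By (4.7), all the events $E(R_k,h_k)$, $k\ge k_0$, occur outside a set of probability at most

$$\frac{|X_0|}M+\mathbb P\big(E(h_{k_0},h_{k_0})^c\big)+\sum_{k\ge k_0}e^{-h_k}.$$

On their intersection, $X_t(B_{R_\infty}^c)=0$ for all $t\le t_\infty$. Let $k_0\to\infty$ and then $M\to\infty$. ∎

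### 4.2 Proof of Theorem 1.2 (ii)

**Lemma 4.2.** *Assume (B2). There is a constant $C_1$ with the following property. For $n\in\mathbb N$, $\delta\in(0,1]$, $s,\lambda>0$ and $0\le t_0<T\le t_0+ns$, the process $N=N^{T,x}$ satisfies*

$$\mathbb P\Big(N_{t_0}\ge\lambda,\ \inf_{t_0\le t<T}N_t<e^{-n\delta}\lambda\Big)\le\Big(C_1\delta^{-\beta}\big(s\,\kappa(e^{-n\delta}\lambda)\big)^\mu\Big)^{n/2}.$$

*Proof.* We first estimate a single descent. Let $\ell>0$, let $S$ be a stopping time, and put $\bar T=(S+2s)\wedge T$. We show that on $\{S<T,\ N_S\ge\ell\}$,

$$\mathbb P_S\big(N_t\le e^{-\delta}\ell\text{ for some }t\in[S,\bar T)\big)\le C\delta^{-\beta}(s\kappa(\ell))^\mu.\tag{4.9}$$

Set $\tau_0=S$ and, for $j\geq1$,

$$S_j=\inf\{t\ge\tau_{j-1}:N_t\le\ell\}\wedge\bar T,\qquad\tau_j=\inf\{t\ge S_j:N_t>2\ell\}\wedge\bar T .$$

Since $N$ has no negative jumps, $N_{S_j}=\ell$ on $\{S_j<\bar T\}$. By (3.2), $\mathbb P_S(S_j<\bar T)\le2^{1-j}$.

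Assumptions (A) and (B2) give $H\le\kappa(\ell)^{\mu/\beta}(u+\ell)$. Moreover, $\int\phi_t^\beta\,dy=C(T-t)^{\mu-1}$. Proposition 3.2 therefore gives, on $\{S_j<\bar T\}$,

$$\mathbb E_{S_j}\int_{S_j}^{\tau_j}\!\!\int(\phi_tH_t)^\beta\,dy\,dt\le C\ell^\beta(s\kappa(\ell))^\mu .$$

Apply Lemma 3.1(i) up to times $T'\uparrow T$, and use $1-e^{-\delta}\ge\delta/2$. The conditional probability of reaching $e^{-\delta}\ell$ during $[S_j,\tau_j)$ is then at most $C\delta^{-\beta}(s\kappa(\ell))^\mu$. This level can only be reached during one of these intervals, so summing over $j$ proves (4.9).

On the event in the lemma, $N$ descends successively to the levels $e^{-i\delta}\lambda$, $1\le i\le n$, within time $ns$. At least $n/2$ of these descents take less than $2s$. By (4.9), each descent has conditional probability at most $\pi:=C\delta^{-\beta}(s\kappa(e^{-n\delta}\lambda))^\mu$ of being completed that quickly before $T$. If $\pi\le1$, a union bound over the set of quick descents gives the estimate $2^n\pi^{n/2}$. If $\pi>1$, this estimate is trivial. ∎

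Assume $I_1=\infty$. Let $\delta_j=\delta_02^{-j\mu/(2\beta)}$, with $\delta_0$ chosen so that $\sum_{j\ge0}\delta_j=1/4$. Put $m=16(1+d/2)\beta/\mu$, and choose $c>0$ such that

$$C_1\delta_0^{-\beta}c^\mu\le e^{-2m-2}.\tag{4.10}$$

In this subsection we use $s_k=\min\{c/\kappa_{k+1},\,h_k^{-2}\}$. This sequence is nonincreasing. By (4.1) and the growth bound on $\kappa_k$,

$$\sum_kh_ks_k<\infty,\qquad\sum_kh_k\sqrt{s_k}=\infty,\qquad s_{k+1}^{-1-d/2}\le Ce^{mh_k}.\tag{4.11}$$

*Step 1: propagation in space.* Fix $R\in\mathbb N$ and define

$$G_k(t)=\{x\in B_R:P_{s_k}X_t(x)\ge e^{-h_k}\}.$$

Consider pairs $(T,x')$ with $T\in\frac14s_{k+1}\mathbb N\cap[h_ks_k,R+1]$ and $x'$ in a $\sqrt{s_{k+1}}$-net of $B_R$. All nets are taken inside $B_R$ and of minimal cardinality, so there are at most $Ce^{mh_k}$ pairs. By Lemma 4.2 with $n=h_k$ and $\delta=1$, and by (4.10), the implication

$$N^{T,x'}_{T-h_ks_k}\ge e^{-2h_k}\quad\Longrightarrow\quad\inf_{T-h_ks_k\le t<T}N_t^{T,x'}\ge e^{-3h_k}\tag{4.12}$$

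fails with probability at most $e^{-(m+1)h_k}$. By the Borel–Cantelli lemma, it almost surely holds for all pairs once $k$ is large.

For such $k$ and $t\in[h_ks_k,R]$, choose the grid time $T$ with $T-t\in(s_{k+1}/4,s_{k+1}/2]$. Put $t'=T-h_ks_k$, so that $t'\in[t-h_ks_k,t]$. We claim that, for large $k$,

$$G_{k+1}(t)\supset\big\{x\in B_R:|x-y|\le\tfrac14h_k\sqrt{s_k}\text{ for some }y\in G_k(t')\big\}.\tag{4.13}$$

Given such $x$ and $y$, let $x'$ be a net point nearest to $x$. Then $|x'-y|\le\frac12h_k\sqrt{s_k}$, and (4.2) gives

$$N_{t'}^{T,x'}=P_{h_ks_k}X_{t'}(x')\ge h_k^{-d/2}e^{-h_k/4}e^{-h_k}\ge e^{-2h_k}.$$

Hence $N_t^{T,x'}\ge e^{-3h_k}$ by (4.12). A second application of (4.2) gives $P_{s_{k+1}}X_t(x)\ge2^{-d}e^{-1}e^{-3h_k}\ge e^{-h_{k+1}}$. This proves (4.13).

Now fix a sample path for which the above holds for every $R\in\mathbb N$, and let $0<a<b<\zeta$. The family $\{X_t:t\le b\}$ is tight because $X$ is càdlàg, and its masses are bounded away from zero. Thus $\inf_{t\le b}X_t(B_{R-1})>0$ for all large $R\ge b$. Fix such an $R$.

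For $s\le1$ we have $\int_{B_R}P_sX_t\,dx\ge X_t(B_{R-1})/C$. Hence, for large $k_0$, the set $G_{k_0}(t)$ is nonempty for every $t\le b$. We also take $k_0$ so large that (4.13) holds for $k\ge k_0$ and $\sum_{k\ge k_0}h_ks_k\le a/2$.

Let $t\in[a/2,b]$ and $k>k_0$. Iterating (4.13) backwards in time and using the convexity of $B_R$, we find a point $y_0\in B_R$ such that

$$G_k(t)\supset\Big\{x\in B_R:|x-y_0|\le\tfrac14\sum_{k_0\le i<k}h_i\sqrt{s_i}\Big\}.$$

The sum diverges by (4.11). Consequently, for all sufficiently large $k$,

$$P_{s_k}X_t(x)\ge e^{-h_k}\qquad\text{on }[a/2,b]\times B_R.\tag{4.14}$$

*Step 2: removing the smoothing.* Fix $R$ and $k$, and write $h=h_k$. For $j\ge0$ put

$$\theta_j=2^{-j}s_k,\qquad\lambda_j=\exp\Big(-h-2h\sum_{i<j}\delta_i\Big)\ge e^{-2h}.$$

Consider pairs $(T,x')$ with $T\in\delta_j\theta_{j+1}\mathbb N\cap[\theta_j,R+1]$ and $x'$ in a $\delta_j\sqrt{\theta_{j+1}}$-net of $B_R$. There are at most $C2^{Cj}e^{mh}$ of them. Apply Lemma 4.2 with $n=h$, $\delta=\delta_j$ and $s=\theta_j$. By (4.10), the implication

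$$N^{T,x'}_{T-\theta_j}\ge\lambda_j\quad\Longrightarrow\quad\inf_{T-\theta_j\le t<T}N^{T,x'}_t\ge e^{-h\delta_j}\lambda_j\tag{4.15}$$

fails with probability at most $e^{-(m+1)h}2^{-j\mu h/4}$. For large $k$, the sum over all $j$ and all pairs is at most $Ce^{-h_k}$. So, almost surely, all the implications (4.15) hold once $k$ is large.

Return to the sample path of Step 1, and choose such a $k$ for which (4.14) holds, $2s_k\le a/2$ and $h\ge2d+1$. Suppose that $P_{\theta_j}X\ge\lambda_j$ on $[a',b]\times B_R$ for some $a'>0$. For $(t,x)\in[a'+\theta_j,b]\times B_R$, choose a pair $(T,x')$ with

$$(1-2\delta_j)\theta_{j+1}<T-t\le(1-\delta_j)\theta_{j+1},\qquad|x-x'|\le\delta_j\sqrt{\theta_{j+1}} .$$

Then $T-\theta_j\in[a',b]$, so (4.2) and (4.15) give

$$P_{\theta_{j+1}}X_t(x)\ge(1-2\delta_j)^{d/2}e^{-\delta_j/2}N_t^{T,x'}\ge e^{-2h\delta_j}\lambda_j=\lambda_{j+1}.$$

Starting from (4.14) and using $\sum_j\theta_j=2s_k$, we conclude that $P_{\theta_j}X_t(x)\ge e^{-2h}$ on $[a,b]\times B_R$ for every $j$. As $j\to\infty$, the measures $P_{\theta_j}X_t(x)\,dx$ converge weakly to $X_t$. Hence $X_t(dx)\ge e^{-2h}dx$ on the interior of $B_R$ for all $t\in[a,b]$. Since $R$ can be taken arbitrarily large, the proof is complete. ∎

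### 4.3 Proof of Theorem 1.2 (iii)

*Extinction.* Assume (B1) and $I_2<\infty$. We first show that for $t\ge0$, $i\in\mathbb N$, $\eta,v>0$ and $s\ge\Lambda/\kappa(\eta)$,

$$\mathbb P\Big(|X_{t+is}|>v,\ \sup_{r\ge t}|X_r|\le\frac{\eta s^{d/2}}\Lambda\Big)\le Cv^{-1/2}e^{-i}\Big(\frac{1+t+s}s\Big)^{d/2}.\tag{4.16}$$

With $Y$ as in Lemma 4.1, put $W_i=\sum_{x\in\sqrt s\,\mathbb Z^d}Y_{t+is}(x)$. Let $\Gamma_i$ now be the event that $|X_{t+js}|\le\eta s^{d/2}/\Lambda$ for all $0\le j<i$. On $\Gamma_{i+1}$, the condition in (4.4) holds at time $t+is$ for every $x$. Summing (4.4) over the lattice and iterating gives

$$\mathbb E[W_i1_{\Gamma_i}]\le e^{-i}\sum_{x\in\sqrt s\,\mathbb Z^d}(P_{t+s}X_0(x))^{1/2}\le Ce^{-i}s^{-d/4}\Big(\frac{1+t+s}s\Big)^{d/2}.$$

The last step uses the compact support of $X_0$. Since $|X_{t+is}|^{1/2}\le Cs^{d/4}W_i$, Markov's inequality yields (4.16).

Fix $M>0$ and a large $k_0$. Apply (4.16) with $t=0$, $\eta=\Lambda M$, $s=1\vee(\Lambda/\kappa(\eta))$ and $i=h_{k_0}$. With $t_{k_0}=sh_{k_0}$, this and (3.2) give

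$$\mathbb P\big(|X_{t_{k_0}}|>e^{-h_{k_0}}\big)\le|X_0|/M+Ce^{-h_{k_0}/2}.$$

Next take $s_k$ from (4.6), and put $t_{k+1}=t_k+3h_ks_k$ for $k\ge k_0$. By (4.1), $t_k$ increases to a finite limit $t_*$, and $t_k\le C_Mh_k$.

If $|X_{t_k}|\le e^{-h_k}$, then by (3.2) the mass later exceeds $e^{-h_k/2}$ with conditional probability at most $e^{-h_k/2}$. For $\eta=e^{-h_k/4}$ and large $k$ we have $e^{-h_k/2}\le\eta s_k^{d/2}/\Lambda$. Thus (4.16), with $i=3h_k$ and $v=e^{-4h_k}$, gives

$$\mathbb P\big(|X_{t_k}|\le e^{-h_k},\ |X_{t_{k+1}}|>e^{-h_{k+1}}\big)\le e^{-h_k/2}+C_Mh_k^{5d/2}e^{-h_k}.$$

The right side is summable in $k$. If $|X_{t_k}|\le e^{-h_k}$ for all $k\ge k_0$, then $\inf_{t\le t_*}|X_t|=0$, and so $\zeta\le t_*$. Letting $k_0\to\infty$ gives $\mathbb P(\zeta=\infty)\le|X_0|/M$. As $M$ is arbitrary, $\zeta<\infty$ almost surely.

*Survival.* Assume (B2) and $I_2=\infty$. Now let $s_k=c/\kappa_{k+1}$, with $c$ as in (4.10). The function $s\mapsto\sup_xP_sX_0(x)$ is positive and nonincreasing. So for every large $k_0$ there is a point $x$ with $P_{s_{k_0}}X_0(x)\ge e^{-h_{k_0}}$.

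Define $t_{k_0}=0$, $T_k=t_k+h_ks_k$ and $t_{k+1}=T_k-s_{k+1}$. Then $t_{k+1}-t_k\ge h_ks_k/2$, so $t_k\to\infty$ by (4.1).

If $P_{s_k}X_{t_k}(x)\ge e^{-h_k}$, then $N_{t_k}^{T_k,x}\ge e^{-2h_k}$ by (4.2). Moreover, $N^{T_k,x}_{t_{k+1}}=P_{s_{k+1}}X_{t_{k+1}}(x)$. Lemma 4.2 with $n=h_k$ and $\delta=1$ therefore gives

$$\mathbb P\big(P_{s_k}X_{t_k}(x)\ge e^{-h_k},\ P_{s_{k+1}}X_{t_{k+1}}(x)<e^{-h_{k+1}}\big)\le e^{-h_k}.$$

Hence $X_{t_k}\ne0$ for all $k\ge k_0$, outside an event of probability at most $\sum_{k\ge k_0}e^{-h_k}$. Letting $k_0\to\infty$ shows that $\zeta=\infty$ almost surely. ∎
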